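\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\setm}{\setminus}
\newcommand{\Np}{N^{1,p}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Nonadditivity of $p$-harmonic measure on arbitrary domains
in Ahlfors regular metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

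\begin{document}
\maketitle

\noindent{\small
{\bf Abstract}.
Let $1<p<2$. We show that the boundary of every bounded domain in $\R^n$,
$n\ge2$, is a union of finitely many sets of $p$-harmonic measure zero, whose
number depends only on $n$ and $p$. In particular, $p$-harmonic measure is not
subadditive on null sets in any such domain. Fatou's theorem also fails in every
bounded domain, with respect to every finite boundary measure which does not charge
the irregular points. Both results hold in all complete Ahlfors $Q$-regular
metric spaces supporting a $p$-Poincar\'e inequality, when $1<p<\min\{2,Q\}$.
Neither symmetry nor boundary regularity is used. The oscillating solutions
needed in the construction are obtained from the Borsuk--Ulam theorem.
}

\bigskip
\noindent
{\small \emph{Key words and phrases}:
Ahlfors regular metric space, Borsuk--Ulam theorem, Fatou theorem,
Perron solution, $p$-harmonic function, $p$-harmonic measure,
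Poincar\'e inequality, subadditivity.
}

\section{Introduction}

This paper concerns the null sets of $p$-harmonic measure in domains about whose
boundary nothing is assumed. In $\R^n$, the $p$-harmonic functions are the
continuous local minimizers of $\int|\nabla u|^p\,dx$. On a metric space,
$|\nabla u|$ is replaced by the minimal $p$-weak upper gradient. The
\emph{$p$-harmonic measure} $\omega_p(E)$ of a set $E\subset\bdy\Om$ is the upper
Perron solution in $\Om$ with boundary data $\chi_E$. For the Laplacian it is the
outer harmonic measure, and so a finite union of null sets is null.

Wolff~\cite{Wolff} discovered that for $p>2$ there are bounded $p$-harmonic
functions in the half-plane which have nontangential limits almost nowhere, and
Lewis~\cite{Lewis} extended this to $1<p<2$. Building on their work,
Llorente--Manfredi--Wu~\cite{LMW} showed that for $p\ne2$ the real line is a
finite union of sets of $p$-harmonic measure zero. Wolff's construction starts
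from a periodic solution and superposes translated and dilated copies of it.

Later work has treated other model domains. Bj\"orn--Bj\"orn--Li~\cite{BBL} used
sphericalization and inversion to carry the example of \cite{LMW} to the unit
ball, equipped with a weight unless $p=n$. Akman--Lewis--Vogel treated the
unweighted disc in \cite{ALV1}, and the failure of Fatou's theorem in complements
of planes in \cite{ALV2}. These constructions all depend on symmetries of the
domain and of the equation. It is natural to ask whether the phenomenon depends on
the geometry at all.

We show that for $p<2$ it does not. Let $X$ be a complete Ahlfors $Q$-regular
metric space supporting a $p$-Poincar\'e inequality, where $1<p<\min\{2,Q\}$.
Our main result, Theorem~\ref{thm-main}, says that \emph{every} bounded domain
$\Om\subset X$, whose complement has positive capacity, satisfies
\begin{equation}\label{eq-main}
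 \bdy\Om=E_0\cup\dots\cup E_k,
 \qquad \omega_p(E_0)=\dots=\omega_p(E_k)=0,
\end{equation}
for some Borel sets $E_i$, with $k$ independent of $\Om$. The boundary may be
fractal or thin, it may contain irregular points, and it may be approached from
infinitely many sides. The result applies to $\R^n$, to Carnot groups and to the
Laakso spaces, among others.

In Theorem~\ref{thm-fatou} we obtain Wolff's theorem in the same generality. If
$\nu$ is a finite measure carried by the regular boundary points, then some bounded
$p$-harmonic function has no limit along any nontangential curve to $\nu$-almost
every point, and some positive $p$-harmonic function tends to infinity
$\nu$-almost everywhere. Thus no such measure can take over the role of harmonic
measure. Unbounded domains are reached in Corollary~\ref{cor-unbdd} through the
sphericalization from \cite{BBL}.

The proof rests on the following observation. If $u$ is a bounded $p$-harmonic
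function of finite energy and $T$ is large, then $Tu+u^2$ and $-Tu+u^2$ fail to be
solutions only by measures of mass $O(T^{p-2})$, which is small when $p<2$. Their
sum is $2u^2$. So we have two almost solutions with a nonnegative sum. To localize
them we need $u$ to be extremely small away from its singular set, and in
Section~\ref{sect-sum} the Borsuk--Ulam theorem provides such $u$ for any compact set.
The remaining small error is absorbed by the boundary, as shown in
Section~\ref{sect-remove}. In Sections~\ref{sect-super} and~\ref{sect-main} the
resulting supersolutions are superposed at rapidly decreasing scales.

Superposition at lacunary scales is Wolff's idea. Imposing finitely many vanishing
averages and iterating the Caccioppoli and Poincar\'e inequalities comes from the
linear theory of Colding--Minicozzi~\cite{CM} and Kleiner~\cite{Kleiner}; here the
Borsuk--Ulam theorem takes the place of their dimension count. The truncation
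estimates in Section~\ref{sect-remove} are of the kind used for measure data by
Boccardo--Gallou\"et~\cite{BG}.

The restrictions on $p$ deserve a comment. For the Laplacian \eqref{eq-main} is
false. It also fails for an interval in $\R$, so the condition $p<Q$ cannot simply
be dropped. Our method does not cover $p>2$, and thus does not recover that part of
the earlier results. We leave open whether \eqref{eq-main} holds in all bounded
domains in $\R^n$ when $2<p\le n$.

\section{Metric spaces and Perron solutions}\label{sect-prelim}

\emph{In the whole paper, $1<p<\infty$ and $X=(X,d,\mu)$ is a complete metric space
with a doubling measure supporting a $p$-Poincar\'e inequality.}

\medskip
Our terminology is that of Bj\"orn--Bj\"orn~\cite{BB}. Thus $g_u$ is the minimal
$p$-weak upper gradient of $u$, $\Np(X)$ is the Newtonian space, and $C_p$ is the
Sobolev capacity. For open $V$, the space $\Np_0(V)$ consists of the functions in
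$\Np(X)$ which vanish outside $V$. We let $\NN$ be the algebra of bounded functions
in $\Np_{\rm loc}(X)$. Pointwise relations between Newtonian functions are meant to
hold outside a set of capacity zero, unless we say otherwise. Recall that $g_u=0$
a.e.\ on each level set of $u$. All integrals are with respect to $\mu$, and are
taken over $X$ if no set is indicated. The Poincar\'e inequality will be used in
the form
\begin{equation}\label{eq-PI}
 \int_B|u-u_B|^p\le Cr^p\int_{CB}g_u^p,\qquad B=B(x,r).
\end{equation}

A function $u\in\Np_{\rm loc}(V)$ is a \emph{(super)minimizer} in $V$ if
$\int_{\vp\ne0}g_u^p\le\int_{\vp\ne0}g_{u+\vp}^p$ for all (nonnegative)
$\vp\in\Np_0(V)$. Continuous minimizers are \emph{$p$-harmonic}. We use the
following facts from \cite[Chapters~5--9]{BB}.

\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item Let $V$ be bounded and open with $C_p(X\setm V)>0$, let $f\in\NN$, and let
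$\psi$ be an arbitrary obstacle. If the class of all $v\in f+\Np_0(V)$ with
$v\ge\psi$ in $V$ is nonempty, then it contains a unique minimizer of
$\int_Vg_v^p$. When there is no obstacle we denote it by $H_Vf$ and choose it
$p$-harmonic in $V$. If $f\le f'$ outside $V$, then $H_Vf\le H_Vf'$.
\item The Caccioppoli and Harnack inequalities and Harnack's convergence theorem
hold for $p$-harmonic functions. Uniformly bounded sequences of $p$-harmonic
functions have subsequences converging locally uniformly to $p$-harmonic functions.
If $u$ is $p$-harmonic in $2B$ and $q>0$, then
\begin{equation}\label{eq-sup}
 \sup_Bu_+^q\le\frac{C_q}{\mu(B)}\int_{2B}u_+^q .
\end{equation}
\item If a bounded sequence in $\Np(X)$ converges outside a set of capacity zero,
then its limit belongs to $\Np(X)$.
\item Every set of capacity zero is contained in a Borel set of capacity zero.
\end{enumerate}

Let $\Om$ be a bounded domain with $C_p(X\setm\Om)>0$, and write $H=H_\Om$. For
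$f:\bdy\Om\to\R$, the \emph{upper Perron solution} $\overline Pf$ is the infimum of
all superharmonic functions $U$ in $\Om$ which are bounded from below and satisfy
$\liminf_{\Om\ni y\to\xi}U(y)\ge f(\xi)$ for every $\xi\in\bdy\Om$. We put
$\omega_p(E)=\overline P\chi_E$, and call $E$ \emph{null} if $\omega_p(E)\equiv0$.
By Bj\"orn--Bj\"orn--Shanmugalingam~\cite[Theorem~5.1]{BBS2},
\begin{equation}\label{eq-PH}
 \overline Pf=Hf\quad\text{in }\Om\text{ for all }f\in\NN .
\end{equation}
Changing $f$ on a set of capacity zero affects neither its membership in $\NN$ nor
$Hf$ in $\Om$. In particular, sets of capacity zero are null. A point $\xi\in\bdy\Om$ is
\emph{regular} if $\overline Pf(y)\to f(\xi)$, as $\Om\ni y\to\xi$, for all
continuous $f$. The irregular points form a set of capacity zero, by the Kellogg
property \cite[Theorem~3.9]{BBS}.

\section{Fluxes and defects}\label{sect-flux}

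Minimizers of the upper gradient energy do not come with an equation, but
subdifferentials are an adequate substitute; cf.\ Gigli--Mondino~\cite{GM}. By
Cheeger~\cite[Section~4]{Cheeger} (see also Eriksson-Bique--Soultanis~\cite{ES}),
there are a measurable family of finite-dimensional normed spaces and a linear
differential $u\mapsto Du$ with values in them, such that $|Du|=g_u$ a.e.\ and the
Leibniz and chain rules hold.

A \emph{flux} of a measurable covector field $\xi$ is a measurable field $z$ in the
dual spaces such that $z\cdot\xi=|\xi|^p$ and $|z|=|\xi|^{p-1}$ a.e. A flux of $u$
is a flux of $Du$. It vanishes a.e.\ on each level set of $u$. In $\R^n$ the only
flux of $u$ is $|\nabla u|^{p-2}\nabla u$. If $z$ and $z'$ are fluxes of $\xi$ and
$\xi'$, then
\begin{equation}\label{eq-mon}
 (z-z')\cdot(\xi-\xi')\ge(|\xi|^{p-1}-|\xi'|^{p-1})(|\xi|-|\xi'|)
 \ge\max\{0,\tfrac12|\xi|^p-C|\xi'|^p\}.
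\end{equation}

\begin{lem}\label{lem-flux}
If $u$ minimizes $\int_Vg_v^p$ over a convex class $\KK$ of functions with finite
energy in $V$, then $u$ has a flux $z$ in $V$ such that
$\int_Vz\cdot D(v-u)\ge0$ for all $v\in\KK$.
\end{lem}

\begin{proof}
If $Du=0$, take $z=0$. Otherwise, separate $\{Dv:v\in\KK\}$ from the open ball in
$L^p(V)$ with centre $0$ and radius $\|Du\|_p$. With $p'=p/(p-1)$, this gives $z$
such that $\|z\|_{p'}=\|Du\|_p^{p-1}$ and $\int_Vz\cdot Dv\ge\|Du\|_p^p$ for all
$v\in\KK$. For $v=u$ there is equality in H\"older's inequality, so $z$ is a flux
of $u$.
\end{proof}

If $z$ is a flux of $u$, and $\Psi$ is a nondecreasing $C^1$ function such that
$\Theta=(\Psi')^{p-1}$ is Lipschitz on the range of $u$, then $\Theta(u)z$ is a
flux of $\Psi(u)$ and
\begin{equation}\label{eq-chain}
 \int\Theta(u)z\cdot D\vp=\int z\cdot D(\Theta(u)\vp)-\int\Theta'(u)\vp g_u^p .
\end{equation}

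\begin{deff}
Let $K$ be compact and let $a\in\NN$ have bounded support. We say that $a$ has
\emph{defect at most $\de$ off $K$} if it has a flux $z$ such that
\[
 \int z\cdot D\vp\ge-\de\|\vp\|_\infty
 \quad\text{for all nonnegative $\vp\in\NN$ vanishing on $K$.}
\]
If this holds with $\de=0$, then $a$ is a \emph{supersolution off $K$}.
\end{deff}

By H\"older's inequality, a supersolution off $K$ is a superminimizer in
$X\setm K$. The next lemma deals with test functions which do not vanish on the
outer boundary.

\begin{lem}\label{lem-outer}
Let $V$ be bounded and open and $K\subset V$ compact. Assume that
$v\in\NN\cap\Np_0(V)$ has a flux $z$ with $\int z\cdot D\vp=0$ for all
$\vp\in\Np_0(V\setm K)$. If $\psi\in\NN$ is nonnegative and vanishes on $K$, then
\[
 \int_{v>0}z\cdot D\psi\le0\le\int_{v<0}z\cdot D\psi .
\]
\end{lem}

\begin{proof}
Testing with $\psi\min\{v_+/t,1\}$ gives
\[
 \int\min\{v_+/t,1\}\,z\cdot D\psi=-\frac1t\int_{0<v<t}\psi g_v^p\le0 .
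\]
Let $t\to0$. For the second inequality, replace $v$ by $-v$.
\end{proof}

\section{Removing a small defect}\label{sect-remove}

\emph{In Sections~\ref{sect-remove} and~\ref{sect-sum} we also assume that $\mu$ is
Ahlfors $Q$-regular and that $p<Q$. The constants $c$ and $C$ depend only on the
data, by which we mean $p$, $Q$ and the constants in the Ahlfors regularity and the
Poincar\'e inequality.}

\medskip
Fix a ball $B=B(x_0,r)$ and let $S(s,t)=\{x:sr<d(x,x_0)<tr\}$. By
Korte~\cite[Theorem~3.3]{Korte}, $X$ is annularly quasiconvex. Hence there is
$L\ge2$, depending only on the data, such that for $1\le s<t$ any two points in the
closure of $S(s,t)$ are joined in $S(s/L,Lt)$ by a curve of length at most $C_tr$. We put
\[
 R=16L^2,\quad \La=16LR,\quad \Sigma=\{x:Rr\le d(x,x_0)\le4Rr\},
\]
and only consider \emph{small} balls, i.e.\ those with $8L\La r<\diam X$. For
$E\subset\La B$, let
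\[
 \capp(E)=\inf\biggl\{\int g_U^p: U\in\Np_0(\La B),\ U\ge1\text{ on }E\biggr\}.
\]
This capacity is subadditive, and
\begin{equation}\label{eq-capball}
 \capp(B(y,\rho))\le C\rho^{Q-p}\quad\text{if }B(y,2\rho)\subset\La B .
\end{equation}
We also have the Sobolev inequality \cite[Theorem~5.51]{BB},
\begin{equation}\label{eq-sob}
 \|U\|_{Qp/(Q-p)}\le C\|g_U\|_p\quad\text{for }U\in\Np_0(\La B).
\end{equation}

\begin{lem}\label{lem-dich}
Let $v\in\Np_0(\La B)$ be $p$-harmonic in $\La B\setm\overline{2B}$, and let $\de>0$.
Assume that
\begin{equation}\label{eq-trunc}
 \int_{\{0<v<t\}\setm2B}g_v^p\le\de t\quad\text{for all }t>0 .
\end{equation}
Then either $v\le0$ on $\Sigma$, or $|v|\le Ct_0$ on $\Sigma$, where
$t_0^{p-1}=\de r^{p-Q}$.
\end{lem}

\begin{proof}
Each point in $\La B\setm4LB$ is joined, outside $4B$, to a point at distance
$2\La r$ from $x_0$ by a curve of length at most $Cr$. Applying \eqref{eq-PI} along
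chains of balls of radius $cr$ centred on these curves shows that
\[
 \int_{X\setm4LB}|w|^p\le Cr^p\int_{X\setm2B}g_w^p\quad\text{for }w\in\Np_0(\La B).
\]
With $w=\min\{v_+,t\}$ and \eqref{eq-trunc}, we get
$\mu(\{v>t\}\setm4LB)\le Cr^Q(t_0/t)^{p-1}$. Thus
$\int_{S(4L,\La)}v_+^q\le Cr^Qt_0^q$ for $q=\frac12(p-1)$, and \eqref{eq-sup} yields
$v\le C_0t_0$ in $S(8L,8LR)$.

Any two points in $\Sigma$ are joined in $S(16L,4LR)$ by a curve of length at most
$Cr$. So if $v>0$ somewhere in $\Sigma$, then Harnack's inequality for $C_0t_0-v$
shows that $C_0t_0-v\le Ct_0$ on $\Sigma$.
\end{proof}

We now show that a small defect can be removed by lowering the function slightly,
provided that its support leaves a part of $K$ free.

\begin{prop}\label{prop-remove}
Let $K\subset\overline B$ be compact with $\ka:=\capp(K)>0$. Assume that
$a\in\NN\cap\Np_0(2B)$ has defect at most $\de>0$ off $K$, and that
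$\capp(\{a\ne0\})\le\frac12\ka$. Then there is a supersolution
$v\in\Np_0(\La B)$ off $K$ such that
\[
 v\ge a-\eta\quad\text{and}\quad|v|\le\|a\|_\infty+\eta\quad\text{in }X,
 \qquad\text{where }\eta^{p-1}=C_1\de/\ka
\]
and $C_1$ depends only on the data.
\end{prop}

\begin{proof}
The constant $C_1$ will be chosen below. Let $v$ minimize the energy in
\[
 \KK=\{v\in\Np_0(\La B): v=a-\eta\text{ on }K,\ v\ge a-\eta\text{ on }\overline{2B}\}.
\]
This is an obstacle problem in $\La B\setm K$. We choose $v$ $p$-harmonic in
$\La B\setm\overline{2B}$. Let $z_v$ be the flux from Lemma~\ref{lem-flux} and $z_a$
the flux from the definition of the defect. By truncation,
$|v|\le\|a\|_\infty+\eta$. Testing with
$(a-\eta-v)_+\in\Np_0(\La B\setm\overline{2B})$ shows that this function has zero
energy, so $v\ge a-\eta$ in $X$. Note that
\begin{equation}\label{eq-test}
 \int(z_v-z_a)\cdot D\vp\le\de\|\vp\|_\infty
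 \quad\text{if }0\le\vp\in\NN\text{ and }v-\vp\in\KK,
\end{equation}
since such $\vp$ vanish on $K$.

First take $\vp=\min\{(v-a)_+,t\}$ in \eqref{eq-test}. The integrand is nonnegative
by \eqref{eq-mon}, and it equals $g_v^p$ on $\{0<v<t\}\setm2B$. Hence
\eqref{eq-trunc} holds and Lemma~\ref{lem-dich} applies.

Suppose that $|v|\le t_1:=Ct_0$ on $\Sigma$. Since $\ka\le Cr^{Q-p}$, we have
$t_1\le\frac12\eta$ if $C_1$ is large. Let
\[
 \psi=\min\{(a-v-t_1)_+,\tfrac12\eta\}\ \text{ in }2RB,
 \qquad\psi=0\ \text{ elsewhere}.
\]
Then $\psi$ vanishes on $\Sigma$, so $\psi\in\Np_0(2RB)$, and $\psi=\frac12\eta$ on
$K$. Let $\zeta:X\to[0,1]$ be a $C/r$-Lipschitz function with $\zeta=1$ on $2RB$
and $\zeta=0$ outside $3RB$, and put $\vp=\frac12\eta\zeta-\psi\ge0$. At points in
$\overline{2B}$ where $\vp>0$ we have $\psi\ge a-v-t_1$, and thus
$v-\vp\ge a-t_1-\frac12\eta\ge a-\eta$. So $v-\vp\in\KK$. By \eqref{eq-mon},
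\eqref{eq-test} and the Caccioppoli inequality in $\Sigma$,
\[
 \int_{a=0}g_\psi^p\le\int(z_a-z_v)\cdot D\psi
 \le\frac\eta2\biggl(\de+\int g_v^{p-1}g_\zeta\biggr)
 \le C\eta(\de+t_1^{p-1}r^{Q-p})\le C\eta\de .
\]
If $0\le U\le1$ is admissible for $\capp(\{a\ne0\})$, then $\max\{2\psi/\eta,U\}$
is admissible for $\capp(K)$ and is constant on $\{a\ne0\}$. Therefore
\[
 \ka\le C\de\eta^{1-p}+\capp(\{a\ne0\})\le(C/C_1+\tfrac12)\ka,
\]
which is impossible if $C_1$ is large.

Hence $v\le0$ on $\Sigma$, and by the maximum principle $v\le0$ outside $RB$.
Finally, let $\vp\in\NN$ be nonnegative and vanish on $K$. Then
$\int z_v\cdot D(\zeta\vp)\ge0$ because $v+\zeta\vp\in\KK$. Moreover,
\[
 \int z_v\cdot D((1-\zeta)\vp)=\int_{v<0}z_v\cdot D((1-\zeta)\vp)\ge0,
\]
by Lemma~\ref{lem-outer} with $\overline{2B}$ as the compact set. So $v$ is a
supersolution off $K$.
\end{proof}

\section{Supersolutions with a positive sum}\label{sect-sum}

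\emph{In this section we assume in addition that $p<2$. As before, $B$ is a small
ball, and $K\subset\overline B$ is compact.}

\medskip
We need two kinds of functions with small defect. The first is a modified
capacitary potential.

\begin{lem}\label{lem-small}
For each $E\subset K$ there is $a\in\Np_0(2B)$ with $\chi_E\le a\le1$, such that
both $\capp(\{a\ne0\})$ and the defect of $a$ off $K$ are at most $C\capp(E)$.
\end{lem}

\begin{proof}
Let $U$ minimize the energy among the functions in $\Np_0(2B)$ which are at least
$1$ on $E$. Then $0\le U\le1$. Multiplying test functions by a cut-off and using
\eqref{eq-sob} shows that $\int g_U^p\le C\capp(E)$. By Lemma~\ref{lem-flux}, $U$
has a flux $z$ with $\int z\cdot D\vp\ge0$ for nonnegative $\vp\in\Np_0(2B)$. Let
$a=\Psi(U)$, where $\Psi(t)=(2t-1)_+^{p'}$. Then $\Theta(t)$ is a constant multiple
of $(2t-1)_+$, and \eqref{eq-chain} gives the bound for the defect. The function
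$2U$ is admissible for $\capp(\{a\ne0\})$.
\end{proof}

The second kind is the heart of the construction. For an integer $N\ge1$, let
$M=\lceil C_2N^Q\rceil$, where $C_2$ is so large that a $\rho/N$-separated subset of
a ball of radius $5\rho$ has at most $M$ points.

\begin{lem}\label{lem-BU}
Let $B'=B(y,\rho)$ with $5B'\subset2B$, and let $0<\la\le\frac12$ satisfy
$(M+1)\la^{Q-p}\le1$. Let $x_1,\dots,x_{M+1}\in B'$ be $4\la\rho$-separated. Then
there are $a_+,a_-\in\Np_0(5B')$ and an index $j$ such that
\[
 a_++a_-\ge0\ \text{ in }X,\qquad a_++a_-=2\ \text{ on }K\cap B(x_j,\la\rho),
\]
$|a_\pm|\le Ce^{CN}$, and $a_\pm$ have defect at most $Ce^{-cN}\rho^{Q-p}$ off $K$.
\end{lem}

\begin{proof}
Let $\phi_j=\min\{1,(2-d(\cdot,x_j)/\la\rho)_+\}$,
$K'=K\cap\bigcup_j\overline{B(x_j,\la\rho)}$ and $V=5B'\setm K'$. For
$\tau\in\R^{M+1}$ with $\max_j|\tau_j|=1$, put
\[
 u_\tau=H_V\biggl(\sum_j\tau_j\phi_j\biggr)\in\Np_0(5B').
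\]
Then $|u_\tau|\le1$, $u_\tau=\tau_j$ on $K\cap B(x_j,\la\rho)$, and
\begin{equation}\label{eq-energy}
 \int g_{u_\tau}^p\le C(M+1)(\la\rho)^{Q-p}\le C\rho^{Q-p}.
\end{equation}
By uniqueness $u_{-\tau}=-u_\tau$, and by comparison
$\|u_\tau-u_{\tau'}\|_\infty\le\max_j|\tau_j-\tau_j'|$.

Cover $4B'\setm2B'$ by at most $M$ balls $B_l$ of radius $\rho/N$ with
$\rho/N$-separated centres. The map $\tau\mapsto(\int_{B_l}u_\tau)_l$ is odd and
continuous, from the boundary of an $(M+1)$-dimensional cube into a space of
dimension at most $M$. By the Borsuk--Ulam theorem it has a zero $\tau$. Let
$u=u_\tau$ and choose $j$ with $|\tau_j|=1$.

For $\frac12\le t\le1$, let $Y_t=\{x:|d(x,y)-3\rho|<t\rho\}$ and
$I(t)=\int_{Y_t}g_u^p$. The function $u$ is $p$-harmonic in $Y_1$ and has mean zero
on each $B_l$. If $\sigma=C_3/N$ with $C_3$ large, and $t-\sigma\ge\frac12$, then
the Caccioppoli inequality, \eqref{eq-PI} and the bounded overlap of the dilated
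balls give
\[
 I(t-\sigma)\le\frac C{(\sigma\rho)^p}\int_{Y_{t-\sigma/2}}|u|^p
 \le\frac C{(\sigma N)^p}I(t)\le\tfrac12I(t).
\]
Iterating and using \eqref{eq-energy}, we obtain $I(\frac12)\le Ce^{-cN}\rho^{Q-p}$.

Let $z$ be the flux of $u$ from Lemma~\ref{lem-flux}. Let $\zeta:X\to[0,1]$ be
$C/\rho$-Lipschitz, with $\zeta=0$ on $\frac52B'$ and $\zeta=1$ outside $\frac72B'$.
If $\vp\in\NN$ vanishes on $K$, then $(1-\zeta)\vp\in\Np_0(V)$. Applying
Lemma~\ref{lem-outer} with $\psi=\zeta(\|\vp\|_\infty\pm\vp)$, and then H\"older's
inequality, we get
\begin{equation}\label{eq-tiny}
 \biggl|\int z\cdot D\vp\biggr|=\biggl|\int z\cdot D(\zeta\vp)\biggr|
 \le\|\vp\|_\infty\int g_u^{p-1}g_\zeta\le Ce^{-c_1N}\rho^{Q-p}\|\vp\|_\infty
\end{equation}
for some $c_1>0$.

Now let $T=4e^{c_1N}$, $\Psi(t)=Tt+t^2$ and $a_\pm=\Psi(\pm u)$. Then
$a_++a_-=2u^2$. On $[-1,1]$ we have $\Theta\le CT^{p-1}$ and $|\Theta'|\le CT^{p-2}$.
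By \eqref{eq-chain}, \eqref{eq-energy} and \eqref{eq-tiny}, the defects of $a_\pm$
are at most
\[
 C(T^{p-1}e^{-c_1N}+T^{p-2})\rho^{Q-p}\le Ce^{-(2-p)c_1N}\rho^{Q-p}. \qedhere
\]
\end{proof}

The following result has no linear counterpart. It is essential that its constants
do not depend on $K$, however thin $K$ is.

\begin{prop}\label{prop-local}
For each $\eps>0$ there are $k_0$ and $A\ge1$, depending only on $\eps$ and the
data, with the following property. For every small ball $B$ and every compact
$K\subset\overline B$, there are supersolutions $s_1,\dots,s_{k_0}\in\Np_0(\La B)$
off $K$ such that $|s_i|\le A$ and
\[
 s_1+\dots+s_{k_0}\ge\chi_K-\eps\quad\text{in }X.
\]
\end{prop}

\begin{proof}
If $\ka=\capp(K)=0$, then $C_p(K)=0$ and we take $s_i=0$. Assume that $\ka>0$, and
let $\rho=c_2\ka^{1/(Q-p)}$. By \eqref{eq-capball}, we can fix $0<c_2<1$, depending
only on the data, so that $5\rho\le r$ and $\capp(B(y,5\rho))\le\frac12\ka$ for all
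$y\in K$. Cover $K$ by balls $B_j$ of radius $\rho$ with $\rho$-separated centres in
$K$. We claim that
\begin{equation}\label{eq-quasiadd}
 \sum_j\capp(K\cap B_j)\le C\ka .
\end{equation}
Indeed, let $0\le U\le1$ be admissible for $\capp(K)$ with $\int g_U^p\le2\ka$. By
\eqref{eq-sob}, $\mu(\{U>\frac12\})\le C\ka^{Q/(Q-p)}\le C\rho^p\ka$. If $\zeta_j$ is
a $1/\rho$-Lipschitz cut-off which is $1$ on $B_j$ and $0$ outside $2B_j$, then
$\zeta_j(2U-1)_+$ is admissible for $K\cap B_j$. Summing the energies and using the
bounded overlap of the balls $2B_j$ proves \eqref{eq-quasiadd}.

We shall first choose a small $\theta>0$ and then a large $N$. Call $B_j$
\emph{heavy} if $\capp(K\cap B_j)>\theta\ka$. There are at most $C/\theta$ heavy
balls. Define $\la$ by $(M+1)\la^{Q-p}=c_3\theta$, where $c_3$ is so small that
$\la\le\frac18$ and any $M$ balls of radius $4\la\rho$ centred in $K$ have total
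capacity at most $\theta\ka$.

In each heavy ball we proceed as follows, starting with $Z_j=K\cap B_j$. As long as
$Z_j$ contains $M+1$ points which are $4\la\rho$-separated, we apply
Lemma~\ref{lem-BU} to them, record the pair $a_\pm$, and remove from $Z_j$ the ball
of radius $\la\rho$ singled out by the lemma. The centres of the removed balls are
$\la\rho$-separated, so this stops after at most $C\la^{-Q}$ steps. The final set
$Z_j$ is covered by $M$ balls of radius $4\la\rho$, and hence
$\capp(Z_j)\le\theta\ka$. Altogether we have recorded at most
$C_\theta N^{Q^2/(Q-p)}$ functions, each with defect at most $Ce^{-cN}\ka$.

If $B_j$ is not heavy, let $Z_j=K\cap B_j$. By \eqref{eq-quasiadd}, the sets $Z_j$
can be split into at most $C/\theta$ groups, each of total capacity at most
$2\theta\ka$. For each group, we record the function which Lemma~\ref{lem-small}
associates with its union. Its defect is at most $C\theta\ka$.

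The sum of all recorded functions is at least $\chi_K$. If $\theta$ is small, each
of them satisfies the assumptions of Proposition~\ref{prop-remove}. We replace each
by the supersolution given there. This lowers the sum by at most
\[
 C\theta^{-1}\theta^{1/(p-1)}+C_\theta N^{Q^2/(Q-p)}e^{-cN/(p-1)} .
\]
Since $p<2$, the first term is less than $\frac12\eps$ for small $\theta$. The
second is then less than $\frac12\eps$ for large $N$. The number and the size of the
functions are bounded in terms of $\theta$ and $N$, and we add zero functions if
necessary.
\end{proof}

\begin{cor}\label{cor-global}
There are $k$ and $A\ge1$, depending only on the data, such that for every open
$\Om\subset X$ and every compact $F\subset\bdy\Om$ the following holds\textup{:}
\begin{itemize}
\item[$(*)$] There are $s_{i,m}\in\NN$, $i=1,\dots,k$, $m=1,2,\dots$\,, which are
superminimizers in $\Om$, such that $|s_{i,m}|\le A$, $\sum_is_{i,m}\ge\frac12$ on
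$F$, and $s_{i,m}\to0$ locally uniformly in $\Om$ as $m\to\infty$.
\end{itemize}
The functions $s_{i,m}$ have bounded support.
\end{cor}

\begin{proof}
Let $r_m\to0$ be small radii. Cover $F$ by balls $B_j$ of radius $r_m$ with
$r_m$-separated centres in $F$. They can be split into $N_0$ families, with $N_0$
depending only on the data, so that the balls $\La B_j$ within each family are
pairwise disjoint. Apply Proposition~\ref{prop-local} to $F\cap\overline{B_j}$ with
$\eps=1/(2N_0)$. For each family and each $i\le k_0$, add the $i$th functions of the
balls in that family. As these vanish outside disjoint balls, their fluxes add up to
a flux of the sum, which is thus a superminimizer in $\Om$. We obtain $k=N_0k_0$
functions, whose sum is at least $1-N_0\eps$ on $F$. They vanish at distance more
than $\La r_m$ from $F$.
\end{proof}

\section{Superposition near the boundary}\label{sect-super}

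\emph{In this section only the assumptions of Section~\ref{sect-prelim} are needed.
We let $\Om$ be a bounded domain with $C_p(X\setm\Om)>0$, and fix $x_0\in\Om$.}

\medskip
Sums of supersolutions are in general not supersolutions. The following lemma is a
substitute, valid when one of the terms is concentrated near the boundary.

\begin{lem}\label{lem-super}
Let $f,\phi\in\NN$ with $\inf\phi>0$. Let $s_m\in\NN$ be superminimizers in $\Om$
such that $|s_m|\le A$ and $s_m\to0$ locally uniformly in $\Om$. Then
\[
 \limsup_{m\to\infty}H(f+\phi s_m)\le Hf\quad\text{in }\Om .
\]
\end{lem}

\begin{proof}
Let $u=Hf$ and $v_m=H(f+\phi s_m)$. For $0<\beta\le1/(4A)$, put
\[
 \Psi(t)=t+\beta(A^2-t^2)\quad\text{and}\quad w_m=(v_m-u-\phi\Psi(s_m))_+ .
\]
Since $\Psi(s_m)\ge s_m$, we have $w_m\in\Np_0(\Om)$, and the $w_m$ are uniformly
bounded. We first show that $w_m^2$ is bounded in $\Np(X)$. In this step we drop the
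index $m$, and the constants may depend on everything except $m$.

Let $z_v$ and $z_s$ be the fluxes of $v$ and $s$ in $\Om$ given by
Lemma~\ref{lem-flux}, and let $G=g_u+g_\phi\in L^p(\Om)$. The function
$b=\phi\Psi'(s)$ is bounded away from $0$ and $\infty$, and $z=b^{p-1}z_s$ is a flux
of $\xi=b\,Ds$. On $\{w>0\}$ we have $Dw=Dv-\xi-e$, where $|e|\le CG$. Moreover,
\[
 z_s\cdot Db=\Psi'(s)z_s\cdot D\phi-2\beta\phi g_s^p\le Cg_s^{p-1}G-cg_s^p .
\]
Testing $z_s$ with $b^{p-1}w^p$ and $z_v$ with $w^p$ gives
\[
 p\int w^{p-1}z\cdot Dw\ge c\int w^pg_s^p-C\int w^pg_s^{p-1}G
 \quad\text{and}\quad\int w^{p-1}z_v\cdot Dw=0 .
\]
With $J=(z_v-z)\cdot(Dv-\xi)$, it follows that
\[
 p\int w^{p-1}J+c\int w^pg_s^p\le C\int w^{p-1}(g_v+g_s)^{p-1}G .
\]
By \eqref{eq-mon} and the boundedness of $w$, we have
$pw^{p-1}J\ge\eps w^p(\frac12g_v^p-Cg_s^p)$ for all sufficiently small $\eps>0$. The
left-hand side therefore dominates a multiple of $\int w^p(g_v+g_s)^p$, and Young's
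inequality yields
\[
 \int w^p(g_v+g_s)^p\le C\int_\Om G^p .
\]
As $g_{w^2}\le Cw(g_v+g_s+G)$, the claim follows.

Now let $v$ be the locally uniform limit in $\Om$ of a subsequence of
$\{v_m\}$. It suffices to show that $v\le u$. Along this subsequence $w_m\to w$,
where $w=(v-u-\beta A^2\phi)_+$ in $\Om$ and $w=0$ outside. Hence $w^2\in\Np_0(\Om)$,
by fact~(c) in Section~\ref{sect-prelim}. Let $t>\beta A^2\sup\phi$ and
$t'=t-\beta A^2\sup\phi$. Since $\max\{w,t'\}$ is a Lipschitz function of $w^2$,
\[
 \vp:=(\max\{w,t'\}-t+\beta A^2\phi)_+\in\Np_0(\Om),
\]
and $\vp=(v-u-t)_+$ in $\Om$. As $v$ is $p$-harmonic,
$\int_{\vp>0}g_v^p\le\int_{\vp>0}g_{v-\vp}^p=\int_{\vp>0}g_u^p$. So the energy of
$u+\vp$ in $\Om$ is at most that of $u$, and $\vp=0$ by uniqueness. Thus $v\le u+t$,
and we let $\beta$ and $t$ tend to $0$.
\end{proof}

\begin{cor}\label{cor-perturb}
Let $f\in\NN$, and let $h_m:X\to[0,1]$ be Lipschitz functions with $Hh_m(x_0)\to0$.
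Then $H(f\pm h_m)\to Hf$ locally uniformly in $\Om$.
\end{cor}

\begin{proof}
By Harnack's inequality, $s_m=Hh_m\to0$ locally uniformly in $\Om$. Since
$Hf\le H(f+h_m)=H(f+s_m)$, Lemma~\ref{lem-super} with $\phi=1$ gives pointwise
convergence, which is locally uniform by compactness. For the other sign, apply this
to $-f$.
\end{proof}

We next multiply the supersolutions from $(*)$ at decreasing scales. None of the
resulting products gains anything at $x_0$, while at each point in $F$ one of them
becomes large.

\begin{prop}\label{prop-cover}
Assume that $(*)$ holds for a compact set $F\subset\bdy\Om$, and let $\eps>0$. Then
there are Lipschitz functions $h_1,\dots,h_k:X\to[0,1]$ such that $\max_ih_i=1$
everywhere on $F$ and $Hh_i(x_0)<\eps$ for all $i$.
\end{prop}

\begin{proof}
Let $\gamma=1/(4kA^2)$, $f_{i,0}=1$ and $f_{i,j}=f_{i,j-1}(1+\gamma s_{i,m_j})$. By
Lemma~\ref{lem-super}, with $f=f_{i,j-1}$ and $\phi=\gamma f_{i,j-1}$, we can choose
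$m_j$ inductively so that
\[
 Hf_{i,j}(x_0)\le Hf_{i,j-1}(x_0)+2^{-j}\quad\text{for }i=1,\dots,k .
\]
Thus $Hf_{i,j}(x_0)\le2$. Since $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$,
\[
 \sum_{i=1}^k\log(1+\gamma s_{i,m})\ge\tfrac12\gamma-k\gamma^2A^2=\tfrac14\gamma
 \quad\text{on }F .
\]
Hence $\max_if_{i,j}\ge T:=e^{j\gamma/(4k)}$ on $F$. Fix $j$ so that $6/T<\eps$.
After a change on a set of capacity zero, we may assume that $f_{i,j}\ge0$
everywhere and $\max_if_{i,j}\ge T$ everywhere on $F$.

By \eqref{eq-PH}, there is $U_i$ in the upper class for $f_{i,j}$ with $U_i(x_0)<3$.
The sets
\[
 G_i=\Bigl\{\xi\in\bdy\Om:\liminf_{\Om\ni y\to\xi}U_i(y)>\tfrac12T\Bigr\}
\]
are relatively open and cover $F$. Choose compact sets $F_i\subset G_i$ which cover
$F$, and Lipschitz functions $h_i:X\to[0,1]$ with $h_i=1$ on $F_i$ and $h_i=0$ on
$\bdy\Om\setm G_i$. Then $2U_i/T$ is in the upper class for $h_i$, and so
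$Hh_i(x_0)\le6/T<\eps$.
\end{proof}

\section{Null sets and the failure of Fatou's theorem}\label{sect-main}

\emph{From now on $\mu$ is Ahlfors $Q$-regular, $1<p<\min\{2,Q\}$, and $k$ is the
number from Corollary~\ref{cor-global}. Except in Corollary~\ref{cor-unbdd}, $\Om$
is an arbitrary bounded domain with $C_p(X\setm\Om)>0$, and $x_0\in\Om$.}

\medskip
By Corollary~\ref{cor-global} and Proposition~\ref{prop-cover}, there are Lipschitz
functions $h_{i,m}:X\to[0,1]$ such that
\begin{equation}\label{eq-him}
 \max_{1\le i\le k}h_{i,m}=1\ \text{ everywhere on }\bdy\Om
 \quad\text{and}\quad\lim_{m\to\infty}Hh_{i,m}(x_0)=0 .
\end{equation}

\begin{thm}\label{thm-main}
The boundary $\bdy\Om$ is a union of $k+1$ Borel sets of $p$-harmonic measure zero.
In particular, there are Borel sets $A_1,A_2\subset\bdy\Om$ with
\[
 \omega_p(A_1)=\omega_p(A_2)=0<\omega_p(A_1\cup A_2).
\]
Moreover, there are positive $p$-harmonic functions $u_1,\dots,u_k$ in $\Om$ such
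that at each regular boundary point at least one of them has the limit $\infty$.
\end{thm}

\begin{proof}
By \eqref{eq-him} and Corollary~\ref{cor-perturb}, we can inductively choose
$m_1<m_2<\dots$ so that $f_{i,l}=h_{i,m_1}+\dots+h_{i,m_l}$ satisfies
$Hf_{i,l}(x_0)\le1-2^{-l}$ for all $i$ and $l$. By Harnack's convergence theorem,
$u_i=1+\lim_{l\to\infty}Hf_{i,l}$ is a positive $p$-harmonic function. Let
\[
 E_i'=\Bigl\{\xi\in\bdy\Om:\lim_{l\to\infty}f_{i,l}(\xi)=\infty\Bigr\}.
\]
These are Borel sets, and they cover $\bdy\Om$ since $\sum_if_{i,l}\ge l$ there. If
$\xi\in E_i'$ is regular, then $\liminf_{y\to\xi}u_i(y)\ge f_{i,l}(\xi)$ for all $l$,
so $u_i$ has the limit $\infty$ at $\xi$.

Let $E_0\subset\bdy\Om$ be a Borel set of capacity zero containing all irregular
points. It is null. For $1\le i\le k$, let $E_i=E_i'\setm E_0$. Then $\eps u_i$ is in
the upper class for $\chi_{E_i}$ for every $\eps>0$, so $E_i$ is null as well.

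Since $\omega_p(\bdy\Om)=1$, there is a first $j\ge1$ for which
$E_0\cup\dots\cup E_j$ is not null. Its $p$-harmonic measure is positive throughout
$\Om$, by Harnack's inequality. Take $A_1=E_0\cup\dots\cup E_{j-1}$ and $A_2=E_j$.
\end{proof}

We turn to boundary limits. Let $d_\Om=\dist(\cdot,X\setm\Om)$, and fix a function
$\psi:(0,\infty)\to(0,\infty)$ with $\psi(t)\to0$ as $t\to0$. A \emph{$\psi$-curve to
$\xi\in\bdy\Om$} is a continuous map $\gamma:[0,1)\to\Om$ such that
$\gamma(t)\to\xi$ as $t\to1$, and
\[
 d(\gamma(t),\xi)\le\psi(d_\Om(\gamma(t)))\quad\text{for all $t$ close to $1$.}
\]
With $\psi(t)=\sqrt t$, every nontangential curve is a $\psi$-curve.

\begin{thm}\label{thm-fatou}
Let $\nu$ be a finite Borel measure on $\bdy\Om$ such that $\nu$-almost every point
is regular. Then the following are true\textup{:}
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
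\item There is a positive $p$-harmonic function in $\Om$ with the limit $\infty$ at
$\nu$-almost every point. In particular, $\nu$ is carried by a set of $p$-harmonic
measure zero.
\item There is a $p$-harmonic function $u:\Om\to[0,1]$ such that for $\nu$-almost
every $\xi$ and every $\psi$-curve $\gamma$ to $\xi$,
\[
 \liminf_{t\to1}u(\gamma(t))=0\quad\text{and}\quad\limsup_{t\to1}u(\gamma(t))=1 .
\]
\end{enumerate}
\end{thm}

The assumption holds whenever $\nu$ vanishes on sets of capacity zero, and it holds
for all $\nu$ if $\Om$ is regular.

\begin{proof}
We first find Lipschitz functions $h_m:X\to[0,1]$ such that
\begin{equation}\label{eq-hm}
 Hh_m(x_0)\to0\quad\text{and}\quad\nu(\{h_m<1\})\to0 .
\end{equation}
Let $\eps>0$ and $f_0=0$. Given $f_{j-1}$, use Corollary~\ref{cor-perturb} to choose
$m$ so that
\[
 H(f_{j-1}+h_{i,m})(x_0)\le Hf_{j-1}(x_0)+2^{-j}\eps\quad\text{for all }i.
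\]
By \eqref{eq-him}, there is $i$ such that $f_j=f_{j-1}+h_{i,m}$ satisfies
$\nu(\{f_j<1\})\le(1-1/k)\nu(\{f_{j-1}<1\})$. For large $j$, the function
$h=\min\{f_j,1\}$ has $Hh(x_0)\le\eps$ and $\nu(\{h<1\})\le\eps$. This proves
\eqref{eq-hm}.

(a) Pass to a subsequence for which $\sum_m\nu(\{h_m<1\})<\infty$ and
$H(h_1+\dots+h_l)(x_0)\le1-2^{-l}$ for all $l$. Then $\sum_mh_m=\infty$
$\nu$-almost everywhere, and we conclude as in the proof of Theorem~\ref{thm-main}.

(b) Let $\sigma_j=0$ for even $j$ and $\sigma_j=1$ for odd $j$. We construct
Lipschitz functions $f_j:X\to[0,1]$, compact sets $F_j$ of regular points, and
numbers $d_j$ decreasing to $0$, such that
\begin{gather}
 f_j=\sigma_j\ \text{ on }F_j,\qquad\nu(\bdy\Om\setm F_j)<2^{-j},\label{eq-F1}\\
 |Hf_j(x)-\sigma_j|<2^{-j}\quad\text{if $x\in\Om$ and }\dist(x,F_j)\le\psi(d_j),
 \label{eq-F2}\\
 |Hf_{j+1}-Hf_j|<2^{-j}\quad\text{on }\{d_\Om\ge d_j\}.\label{eq-F3}
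\end{gather}
Start with $f_0=0$ and a suitable $F_0$. Given $f_j$ and $F_j$, regularity and
compactness show that \eqref{eq-F2} holds for all small $d_j$. Let
$f_{j+1}=\max\{f_j,h_m\}$ if $\sigma_{j+1}=1$, and $f_{j+1}=\min\{f_j,1-h_m\}$
otherwise. Then $|f_{j+1}-f_j|\le h_m$ and $f_{j+1}=\sigma_{j+1}$ on $\{h_m=1\}$. By
\eqref{eq-hm} and Corollary~\ref{cor-perturb}, a large $m$ gives \eqref{eq-F3} and
allows us to choose $F_{j+1}$ as in \eqref{eq-F1}.

The functions $Hf_j$ converge locally uniformly to a $p$-harmonic function
$u:\Om\to[0,1]$, and $|u-Hf_j|\le2^{1-j}$ on $\{d_\Om\ge d_j\}$. By \eqref{eq-F1},
$\nu$-almost every $\xi$ lies in $F_j$ for all large $j$. If $\gamma$ is a
$\psi$-curve to such a point, then there are $t_j\to1$ with
$d_\Om(\gamma(t_j))=d_j$. For large $j$ we have $d(\gamma(t_j),\xi)\le\psi(d_j)$, and
\eqref{eq-F2} gives $|u(\gamma(t_j))-\sigma_j|\le3\cdot2^{-j}$.
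\end{proof}

For unbounded $\Om$, Perron solutions are taken with respect to
$\bdy\Om\cup\{\infty\}$, as in \cite{BBL}. Since $p<Q$, the point at infinity has
positive capacity in the sphericalization, and we leave it out.

\begin{cor}\label{cor-unbdd}
Assume in addition that $p>\frac12Q$, and let $\Om\subset X$ be an arbitrary
unbounded domain. Then its finite boundary $\bdy\Om$ is a union of $k+1$ Borel sets
of $p$-harmonic measure zero.
\end{cor}

\begin{proof}
Let $\widehat X=X\cup\{\infty\}$ be the sphericalization from \cite{BBL}, with the
measure $\hat\mu$ used there. It is compact and doubling, it supports a
$p$-Poincar\'e inequality, and $\{\infty\}$ has positive capacity in it, by
\cite[Proposition~5.1 and Lemma~5.3]{BBL}. Newtonian functions with bounded support
in $X$, subsets of $X$ of capacity zero, and superminimizers and Perron solutions in
$\Om$ are the same for $X$ and $\widehat X$, by
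\cite[Proposition~4.4, Lemma~4.5 and Theorem~6.3]{BBL}.

Exhaust $\bdy\Om$ by increasing compact sets $F_m\subset X$. By
Corollary~\ref{cor-global}, each of them satisfies $(*)$ in $X$, and hence in
$\widehat X$, where Section~\ref{sect-super} applies. We thus obtain \eqref{eq-him}
with $\bdy\Om$ replaced by $F_m$. In the proof of Theorem~\ref{thm-main} we then
still have $\sum_if_{i,l}\to\infty$ at every point in $\bdy\Om$, and the sets
$E_0,\dots,E_k$ are obtained as there.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALV1} \textsc{Akman, M., Lewis, J. and Vogel, A.},
On a theorem of Wolff revisited, arXiv:2002.04677.

\bibitem{ALV2} \textsc{Akman, M., Lewis, J. and Vogel, A.},
Failure of Fatou type theorems for solutions to PDE of $p$-Laplace type in domains
with flat boundaries, arXiv:2109.04952.

\bibitem{BB} \textsc{Bj\"orn, A. and Bj\"orn, J.},
\emph{Nonlinear Potential Theory on Metric Spaces}, EMS Tracts in Mathematics
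\textbf{17}, European Math. Soc., Z\"urich, 2011.

\bibitem{BBL} \textsc{Bj\"orn, A., Bj\"orn, J. and Li, X.},
Sphericalization and $p$-harmonic functions on unbounded domains in Ahlfors regular
metric spaces, arXiv:1810.01580.

\bibitem{BBS} \textsc{Bj\"orn, A., Bj\"orn, J. and Shanmugalingam, N.},
The Dirichlet problem for $p$-harmonic functions on metric spaces,
\emph{J. Reine Angew. Math.} \textbf{556} (2003), 173--203.

\bibitem{BBS2} \textsc{Bj\"orn, A., Bj\"orn, J. and Shanmugalingam, N.},
The Perron method for $p$-harmonic functions in metric spaces,
\emph{J. Differential Equations} \textbf{195} (2003), 398--429.

\bibitem{BG} \textsc{Boccardo, L. and Gallou\"et, T.},
Non-linear elliptic and parabolic equations involving measure data,
\emph{J. Funct. Anal.} \textbf{87} (1989), 149--169.

\bibitem{Cheeger} \textsc{Cheeger, J.},
Differentiability of Lipschitz functions on metric measure spaces,
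\emph{Geom. Funct. Anal.} \textbf{9} (1999), 428--517.

\bibitem{CM} \textsc{Colding, T. H. and Minicozzi, W. P., II},
Harmonic functions on manifolds, \emph{Ann. of Math.} \textbf{146} (1997), 725--747.

\bibitem{ES} \textsc{Eriksson-Bique, S. and Soultanis, E.},
Curvewise characterizations of minimal upper gradients and the construction of a
Sobolev differential, arXiv:2102.08097.

\bibitem{GM} \textsc{Gigli, N. and Mondino, A.},
A PDE approach to nonlinear potential theory in metric measure spaces,
\emph{J. Math. Pures Appl.} \textbf{100} (2013), 505--534.

\bibitem{Kleiner} \textsc{Kleiner, B.},
A new proof of Gromov's theorem on groups of polynomial growth,
\emph{J. Amer. Math. Soc.} \textbf{23} (2010), 815--829.

\bibitem{Korte} \textsc{Korte, R.},
Geometric implications of the Poincar\'e inequality,
\emph{Results Math.} \textbf{50} (2007), 93--107.

\bibitem{Lewis} \textsc{Lewis, J. L.},
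Note on a theorem of Wolff, in \emph{Holomorphic Functions and Moduli, Vol.~I},
pp. 93--100, Springer, New York, 1988.

\bibitem{LMW} \textsc{Llorente, J. G., Manfredi, J. J. and Wu, J.-M.},
$p$-harmonic measure is not additive on null sets,
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} \textbf{4} (2005), 357--373.

\bibitem{Wolff} \textsc{Wolff, T. H.},
Gap series constructions for the $p$-Laplacian,
\emph{J. Anal. Math.} \textbf{102} (2007), 371--394.

\end{thebibliography}
\end{document}
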